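# Almost all zeros of prime-order Dirichlet L-functions over F_q[x] are simple

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a finite field $\mathbb F_q$ and a prime $\ell\nmid q$. We prove that the $L$-function of a character of order $\ell$ and conductor of degree $n$ has, on average, $O((\log n)^4)$ non-simple zeros. Thus 100% of the zeros are simple. The previous proportion for quadratic characters was 67.25%. For quadratic characters we also prove partial forms of the linear independence hypothesis with $q$ fixed.

## 1. Introduction

Let $\mathcal X_n$ be the set of primitive Dirichlet characters of $\mathbb F_q[x]$ of order $\ell$ whose conductor has degree $n$. We consider $n\ge2$ with $\mathcal X_n\neq\emptyset$ and give $\mathcal X_n$ the uniform measure. For $\chi\in\mathcal X_n$,
$$L(u,\chi)=\sum_{a\text{ monic}}\chi(a)u^{\deg a}$$
is a polynomial of degree $n-1$. Apart from a possible simple zero at $u=1$, its zeros lie on $|u|=q^{-1/2}$. Let $M(\chi)$ be the number of non-simple zeros, counted with multiplicity.

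For $\ell=2$ the characters are $\chi_f=(\cdot/f)$, with $f$ in the set $\mathcal H_n$ of monic squarefree polynomials of degree $n$. Put $g=\lfloor(n-1)/2\rfloor$. The nontrivial zeros are $q^{-1/2}\exp(\pm i\theta_j)$ with $\theta_1,\dots,\theta_g\in[0,\pi]$. Up to $u\mapsto-u$, they are the zeros of the zeta function of $y^2=f(x)$.

### Previous results

Random matrix conjectures predict that 100% of the zeros are simple when $q$ is fixed and $n\to\infty$. The best result we know is due to Bui and Florea [BF]. Using pair correlation in $\mathcal H_{2g+1}$, they obtained the proportion
$$\tfrac32-\tfrac1{\sqrt2}\cot\tfrac1{\sqrt2}=0.6725\ldots.$$
Aubry and Blache [AB] constructed, for each $q$, infinitely many real quadratic function fields with only simple zeros. At the central point, Koymans, Pagano and Shusterman [KPS] recently proved 100% non-vanishing for $\ell=2$, $q\equiv1\pmod 8$ and odd $n$.

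In the opposite regime, with $n$ fixed and $q\to\infty$, the numbers $\pi,\theta_1,\dots,\theta_g$ are generically linearly independent over $\mathbb Q$. See Kowalski [Ko] and Bailleul, Devin, Keliher and Li [BDKL]. Those bounds give no information for fixed $q$ and large $n$.

### New results

**Theorem A.** For every prime $\ell\nmid q$,
$$\frac1{|\mathcal X_n|}\sum_{\chi\in\mathcal X_n}M(\chi)\ll_{q,\ell}(\log n)^4 .$$
For $\ell=2$ the implied constant is absolute.

**Theorem B.** Let $q$ be odd and let $P$ be a uniformly random monic irreducible polynomial of degree $n$. Then $\Pr(M(\chi_P)\ge y)\ll2^{-y/30}$ for all $y\geq 0$, with an absolute implied constant.

The *angle rank* of $f$ is $\dim_{\mathbb Q}\langle\pi,\theta_1,\dots,\theta_g\rangle-1$. Below, $q$ is any fixed odd prime power, and "almost all" means a proportion $1-o(1)$ as $n\to\infty$.

**Theorem C.**

1. For almost all $f\in\mathcal H_n$ there is a set $J\subseteq\{1,\dots,g\}$ of size $g-o(g)$ with the following property. For every $J'\subseteq J$ with $|J'|\le\sqrt n$, the numbers $\pi$ and $\theta_j$ $(j\in J')$ are linearly independent over $\mathbb Q$.
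2. The average angle rank on $\mathcal H_n$ is at least $(\frac13-o(1))g$.

**Corollary D.** The following hold for almost all $f\in\mathcal H_n$.

1. The Jacobian of $y^2=f(x)$ is isogenous to $B\times\prod A_i$, where $\dim B=o(g)$. The $A_i$ are absolutely simple, pairwise geometrically non-isogenous, and of dimension at least $\sqrt n$.
2. Put $\Pi_f(N)=Nq^{-N/2}\sum_{\deg Q=N}\chi_f(Q)$, the sum being over monic primes. The limiting distribution in $N$ of $\Pi_f(N)/\sqrt{2g}$ tends to the standard Gaussian as $n\to\infty$.

Cha [Cha] proved central limit theorems of this kind assuming linear independence. We do not prove full linear independence, nor that $M(\chi)=0$ for almost all $\chi$.

### Method and credit

We start from the idea used in [BDKL], following Chavdarov and Kowalski. An exceptional configuration of zeros imposes congruence conditions on the $L$-polynomial, and equidistribution of Frobenius makes those conditions rare.

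Their sieve uses many primes with large monodromy groups, which forces $q$ to be large. We use one modulus, the square of the prime of $\mathbb Q(\mu_\ell)$ above $\ell$. For quadratic characters this modulus is $4$. The required equidistribution then follows from Weil's bound for every $q$.

The reduction modulo $2$ is well known [CDF+], and was applied to non-vanishing in [ELS]. The symbols $s_j$ that govern the next term are analogues of the spins of prime ideals [FIMR, KM].

Besides standard algebra, we use two results.

* **Weil's bound** [LN, Theorem 5.41]. Let $\Psi$ be a character of order $\ell$ of $\mathbb F_{q^d}^\times$. If $G$ is monic, is not an $\ell$-th power, and has $N$ distinct roots, then $|\sum_{\xi\in\mathbb F_{q^d}}\Psi(G(\xi))|\le(N-1)q^{d/2}$.
* **Kurlberg–Pomerance** [KP, Theorem 1(1)]. If $\varepsilon(d)\to0$, then the order of $2$ modulo the odd part of $d$ is at least $d^{1/2+\varepsilon(d)}$ for all but $o(n)$ integers $d\le n$.

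## 2. A second-order congruence

Put $\omega=\exp(2\pi i/\ell)$ and $\lambda=\omega-1$, so that $\omega^s\equiv1+s\lambda\pmod{\lambda^2}$. Embed $\overline{\mathbb Q}$ in $\overline{\mathbb Q}_\ell$. A bar denotes reduction to $\overline{\mathbb F}_\ell$. The field $K=\mathbb Q_\ell^{\rm nr}(\omega)$ has uniformizer $\lambda$.

Since $\ell\nmid q$, the conductor $f$ of $\chi\in\mathcal X_n$ is squarefree. Put
$$F_\chi=(1-qu)L(u,\chi),\qquad E_f=\prod_{P\mid f}(1-u^{\deg P}).$$
As $\chi$ is congruent modulo $\lambda$ to the principal character modulo $f$,
$$F_\chi\equiv E_f\pmod\lambda.\tag{1}$$

Let $\psi$ have order $\ell$ and prime conductor $P$ of degree $d$. Then $\ell\mid q^d-1$. Define $s_j\in\mathbb F_\ell$ and $S_\psi\in\mathbb F_\ell[u]$ by
$$\psi(x^{q^j}-x)=\omega^{s_j}\quad(1\le j<d),\qquad S_\psi(u)=\sum_{j=1}^{d-1}s_ju^j.$$

**Lemma 1.** Let $f=Pf_1$ and write correspondingly $\chi=\psi\chi_1$. There are $V,R\in\mathbb Z[\omega][u]$ and $b\in\mathbb F_\ell$ such that
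$$F_\chi=(1-u^d)V+\lambda R,\qquad \bar V=\bar E_{f_1},\qquad \bar R=\bar E_{f_1}\cdot(S_\psi+bu^d).$$

*Proof.* Let $D_j$ be the product of all monic polynomials of degree $j$. Carlitz's identity is $D_j=(x^{q^j}-x)D_{j-1}^q$. It holds because a prime of degree $\delta$ divides $D_j$ exactly $\sum_{1\le i\le j/\delta}q^{j-i\delta}$ times.

For $j<d$, the coefficient $c_j$ of $u^j$ in $L(u,\psi)$ satisfies
$$c_j\equiv q^j+\psi(D_j)-1\pmod{\lambda^2}.$$
Hence $c_j-qc_{j-1}\equiv\lambda s_j\pmod{\lambda^2}$ for $1\le j<d$. The top coefficient of $F_\psi$ is $-1$ modulo $\lambda$ by (1). So for some $b_0\in\mathbb F_\ell$,
$$F_\psi\equiv1-u^d+\lambda(S_\psi+b_0u^d)\pmod{\lambda^2}.\tag{2}$$

For $a$ coprime to $f$ we have $\chi(a)\equiv\psi(a)+\chi_1(a)-1\pmod{\lambda^2}$. Summing over such monic $a$ gives
$$F_\chi\equiv F_\psi E^*+F_{\chi_1}\cdot(1-\chi_1(P)u^d)-(1-u^d)E_{f_1}\pmod{\lambda^2},$$
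where $E^*=\prod_{Q\mid f_1}(1-\psi(Q)u^{\deg Q})$, and $F_{\chi_1}=1$ if $f_1=1$.

Both $E^*$ and $F_{\chi_1}$ are congruent to $E_{f_1}$ modulo $\lambda$. Write $\chi_1(P)=\omega^{b_1}$ and insert (2). This gives the lemma with $V=E^*+F_{\chi_1}-E_{f_1}$ and $b=b_0-b_1$. ∎

Write $d=e(d)m(d)$, with $e(d)$ a power of $\ell$ and $\ell\nmid m(d)$. By (1), the roots of $F_\chi$ are $\ell$-adic units. For $\zeta\in\overline{\mathbb F}_\ell^\times$, the *cluster* $C_\zeta$ is the multiset of roots that reduce to $\zeta$. Again by (1),
$$|C_\zeta|=\sum_{P\mid f,\ \zeta^{\deg P}=1}e(\deg P).$$
We say that $\zeta$ *belongs to* $P$ if $P$ is the only prime in this sum. We say that $\zeta$ is *shared* if there are at least two.

Let $\tilde\zeta\in K$ be the Teichmüller lift of $\zeta$.

**Lemma 2.** Suppose that $\zeta$ belongs to $P$ and $S_\psi(\zeta)+b\ne0$. Then the numbers $z/\tilde\zeta-1$, for $z\in C_\zeta$, are the roots of an Eisenstein polynomial over $K$. In particular, if $\zeta$ belongs to $P$ and $S_\psi(\zeta)\notin\mathbb F_\ell$, every zero in $C_\zeta$ is simple.

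*Proof.* The absolute Galois group of $K$ preserves $C_\zeta$. So the monic polynomial with the stated roots is defined over $K$. All its roots have positive valuation. Its constant term has the same valuation as $F_\chi(\tilde\zeta)=\lambda R(\tilde\zeta)$, and $R(\tilde\zeta)$ is a unit by Lemma 1. ∎

## 3. Distribution of the symbols

Put $h=\lfloor(d-1)/2\rfloor$ and $\mathbf s=(s_1,\dots,s_h)$.

**Lemma 3.** Let $\psi$ be uniformly random among characters of order $\ell$ with prime conductor of degree $d$. If $\mathcal L\subseteq\mathbb F_\ell^h$ is an affine subspace of codimension $\rho$, then
$$\Pr(\mathbf s\in\mathcal L)\le7\cdot2^{-\rho/2}.$$
For $\ell=2$ this probability is at most $12\cdot2^{-3\rho/5}$.

*Proof.* We can sample $\psi$ as $a\mapsto\Psi(a(\xi))$. Here $\Psi$ is a uniform character of order $\ell$ of $\mathbb F_{q^d}^\times$, and $\xi$ is a uniform element of degree $d$ over $\mathbb F_q$. There are at least $q^d/2$ such elements, and at most $2q^{d/2}$ other elements in $\mathbb F_{q^d}$.

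Let $\mathbf c\in\{0,\dots,\ell-1\}^h$ be nonzero, with last nonzero coordinate $c_i$. Put $G=\prod_j(x^{q^j}-x)^{c_j}$. A prime of degree $i$ divides $G$ exactly $c_i$ times, so $G$ is not an $\ell$-th power. It has at most $2q^i$ distinct roots. Weil's bound gives
$$|\mathbb E\,\omega^{\mathbf c\cdot\mathbf s}|\le4(q^i+1)q^{-d/2}\le6q^{i-d/2}.$$

The linear forms that are constant on $\mathcal L$ make up a space of dimension $\rho$. For an integer $0\le w\le\rho$, those whose last $w$ coordinates vanish make up a subspace of dimension at least $\rho-w$. Orthogonality of characters on this subspace gives
$$\Pr(\mathbf s\in\mathcal L)\le\ell^{w-\rho}+6q^{-w-1/2}.$$
Take $w=\lfloor\rho/2\rfloor$ in general. For $\ell=2$ take $w=\lfloor2\rho/5\rfloor$ and use $q^2\ge9>2^3$. ∎

The remaining symbols are controlled by a symmetry. Modulo $P$ we have $(x^{q^{d-j}}-x)^{q^j}\equiv-(x^{q^j}-x)$. Therefore
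$$q^js_{d-j}=s_j+\epsilon,\qquad\text{where }\psi(-1)=\omega^\epsilon.\tag{3}$$
The constant $\epsilon$ depends only on $q,d,\ell$, and vanishes if $d$ is even.

Let $\zeta^d=1$, where $\zeta$ lies in $\overline{\mathbb F}_\ell$ or, if $\ell=2$, in any commutative $\mathbb F_2$-algebra. Put
$$t_j=t_j(\zeta)=\zeta^j+(q\zeta)^{-j},\qquad\tau=\tau(\zeta)=t_1.$$
By (3),
$$S_\psi(\zeta)=\sum_{j=1}^hs_jt_j+\epsilon\sum_{j=1}^h(q\zeta)^{-j}+s_{d/2}\zeta^{d/2},\tag{4}$$
where the last term is omitted if $d$ is odd.

**Lemma 4.** The elements $1,t_1,\dots,t_h$ span $\mathbb F_\ell[\tau]$.

*Proof.* The recurrence $t_{j+1}=\tau t_j-q^{-1}t_{j-1}$ shows that, for $j\ge1$, $t_j$ is a monic polynomial of degree $j$ in $\tau$. So $1$ and all the $t_j$ span $\mathbb F_\ell[\tau]$. Now use $t_{j+d}=t_j$, $t_{d-j}=q^jt_j$ and $t_0=2$. If $d$ is even, also use $t_{d/2}\in\mathbb F_\ell$; this element is $0$ when $\ell=2$. ∎

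For $\zeta\in\overline{\mathbb F}_\ell^\times$ put $k(\zeta)=[\mathbb F_\ell(\tau):\mathbb F_\ell]$. Since $\zeta^2-\tau\zeta+q^{-1}=0$, we have $\zeta\in\mathbb F_{\ell^{2k(\zeta)}}$.

If $\zeta^d=1$, then by (4) and Lemma 4 the condition $S_\psi(\zeta)\in\mathbb F_\ell$ confines $\mathbf s$ to an affine subspace of codimension $k(\zeta)-1$. Hence
$$\Pr(S_\psi(\zeta)\in\mathbb F_\ell)\ll2^{-k(\zeta)/2}.\tag{5}$$

## 4. Proof of Theorem A

Let $\nu$ be the order of $q$ modulo $\ell$, and put $\kappa=(\ell-1)/\nu\ge1$. With $|\mathcal X_0|=1$, the prime polynomial theorem gives
$$\sum_n|\mathcal X_n|u^n=\prod_{\nu\mid\deg P}\bigl(1+(\ell-1)u^{\deg P}\bigr)=\frac{H(u^\nu)}{(1-q^\nu u^\nu)^{\kappa}}.$$
Here $H(u^\nu)$ is holomorphic for $|u|<q^{-1/2}$ and positive at $u=1/q$. Thus $|\mathcal X_n|\asymp q^nn^{\kappa-1}$ when $\nu\mid n$, and
$$|\mathcal X_{n-d}|\ll q^{-d}|\mathcal X_n|.$$
For $\ell=2$ the constant is absolute, because $|\mathcal H_n|=q^n-q^{n-1}$ for $n\ge2$.

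So $\chi$ has prescribed components at prescribed primes of total degree $d$ with probability $O(q^{-d})$. There are $O(q^d/d)$ characters of order $\ell$ with prime conductor of degree $d$. We also use, for $\ell\nmid r$, the estimates
$$\sum_{d\le n,\ r\mid d}\frac1d\ll\frac{\log n}r,\qquad\sum_{d\le n,\ r\mid d}\frac{e(d)}d\ll\frac{(\log n)^2}r.$$

By Lemma 2, a non-simple zero lies in a cluster of one of two kinds.

*Shared clusters.* Group the $\zeta$ by their order $r$. The expected total size of the shared clusters is
$$\ll\sum_{r\le n,\ \ell\nmid r}\varphi(r)\sum_{d\le n,\ r\mid d}\frac{e(d)}d\sum_{d'\le n,\ r\mid d'}\frac1{d'}\ll(\log n)^4.\tag{6}$$

*Clusters belonging to a prime, with $S_\psi(\zeta)\in\mathbb F_\ell$.* By (5), their expected total size is
$$\ll\sum_{d\le n}\frac{e(d)}d\sum_{\zeta^d=1}2^{-k(\zeta)/2}\ll(\log n)^2\sum_{k\ge1}2^{-k/2}\sum_{r\mid\ell^{2k}-1}\frac{\varphi(r)}r.$$
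The divisor bound shows that the innermost sum is $O_\ell(2^{k/4})$. So this contribution is $O((\log n)^2)$. ∎

## 5. Proof of Theorem B

Put $F=F_{\chi_P}$. If $n$ is odd, then $\bar F=1-u^n$ is separable and $M(\chi_P)=0$. Assume that $n$ is even.

Let $A\in\mathbb Z[u]$ be primitive and of maximal degree subject to $A^2\mid F$. Then $M(\chi_P)\le3\deg A$. The roots of $A$ are $2$-adic units on the circle $|u|=q^{-1/2}$, so they are permuted by $z\mapsto1/(qz)$. Hence $\bar A$ is palindromic of degree $\deg A$. If $\deg A=D\ge1$, there are at most $2^{D/2}$ possibilities for $\bar A$.

Fix one possibility and a monic lift $A_0\in\mathbb Z[u]$. Then $A^2\equiv A_0^2\pmod4$. So $F$ vanishes in the free $\mathbb Z/4$-module $(\mathbb Z/4)[u]/(A_0^2)$. By (2), this determines the image of $S_{\chi_P}+b_0u^n$ in
$$\mathcal R=\mathbb F_2[u]/(\bar A^2).$$

In $\mathcal R$ we have $u^n=1$. Apply (4) with $\zeta=u$. It shows that $\sum_{j\le h}s_jt_j$ is determined modulo the span of $1$ and $u^{n/2}$.

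The ring $\mathcal R$ has dimension $2D$ and is generated by $1$ and $u$ as an $\mathbb F_2[\tau]$-module. Thus $\dim\mathbb F_2[\tau]\ge D$. By Lemma 4, $\mathbf s$ lies in a fixed affine subspace of codimension at least $D-2$. Lemma 3 gives
$$\Pr(\deg A=D)\ll2^{D/2}\,2^{-3D/5}=2^{-D/10}.$$
Sum over $D\ge y/3$. ∎

## 6. Proof of Theorem C

Now $\ell=2$ and $n$ is large. Let $W$ be the valuation ring of $K=\mathbb Q_2^{\rm nr}$. Put $I=\mathrm{Gal}(\overline{\mathbb Q}_2/K)$ and normalize $v(2)=1$.

We use the action of $I$ to show that linear relations have constant coefficients on clusters. We then exclude short relations between clusters.

### 6.1. Good clusters

Put $T=\sqrt n(\log n)^2$. Call $\zeta$ *good* if it belongs to a prime and $k(\zeta)\ge T$. This depends only on the degrees of the prime factors of $f$.

We claim that the expected number of roots outside good clusters is $o(n)$. Shared clusters are covered by (6). The others contribute $O(\sum_{d\le n}p(d))$, where $p(d)$ is the proportion of the $m(d)$-th roots of unity with $k(\zeta)<T$.

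Apply Kurlberg–Pomerance with $\varepsilon(d)=5\log\log d/\log d$. For all but $o(n)$ integers $d\le n$, the order of $2$ modulo $m=m(d)$ is at least $\sqrt n(\log n)^4$.

For such $d$, let $\zeta$ have order $m/r$. The kernel of $(\mathbb Z/m)^\times\to(\mathbb Z/(m/r))^\times$ has at most $r$ elements. Hence $2k(\zeta)\ge\sqrt n(\log n)^4/r$, and $k(\zeta)<T$ forces $r>\log n$. The claim follows from
$$\sum_{d\le n}p(d)\le o(n)+\sum_{d\le n}\ \sum_{r\mid d,\ r>\log n}\frac1r=o(n).$$

Choose a set $\mathcal Z$ of representatives of the good $\zeta$ modulo inversion. The map $\zeta\mapsto\tau(\zeta)$ is injective on $\mathcal Z$. Complex conjugation $z\mapsto1/(qz)$ exchanges $C_\zeta$ and $C_{1/\zeta}$. So the zeros in $\bigcup_{\zeta\in\mathcal Z}C_\zeta$ correspond bijectively to a set $J$ of indices of angles. By Markov's inequality, $|J|=g-o(g)$ for almost all $f$.

### 6.2. Three generic properties

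Let $\zeta\in\mathcal Z$ belong to $P$, of degree $d=em$. Put $S=S_{\chi_P}$, take $b$ from Lemma 1, and define
$$\gamma_\zeta=\sum_{i=1}^{m-1}s_{ei}\zeta^{ei}.$$
Let $\mathcal Z^+\subseteq\mathcal Z$ be the subset on which $d$ is even. For $\zeta\in\mathcal Z^+$ also define
$$\alpha_\zeta=S(\zeta)+b,\qquad\beta_\zeta=\zeta S'(\zeta)+d/2,\qquad\iota_\zeta=\alpha_\zeta^{e-1}/\beta_\zeta^{e},$$
the last when $\beta_\zeta\ne0$.

**Lemma 5.** Almost all $f$ have the following properties.

* **(G1)** $\alpha_\zeta,\beta_\zeta\notin\mathbb F_2$ for all $\zeta\in\mathcal Z^+$.
* **(G2)** $\iota_\zeta\ne\iota_{\zeta'}$ for distinct $\zeta,\zeta'\in\mathcal Z^+$ with the same $e$.
* **(G3)** $\sum_{\zeta\in Z}\gamma_\zeta\notin\mathbb F_4$ for all nonempty $Z\subseteq\mathcal Z$ with $|Z|\le\sqrt n$.

*Proof.* Condition on the multiset of degrees of the prime factors. A prime to which a good $\zeta$ belongs is the only factor of its degree. These primes are therefore independent and uniformly distributed.

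*Proof of (G1).* For even $d$, (3) gives
$$\alpha_\zeta=\sum_{j\le h}s_jt_j+a,\qquad\beta_\zeta=\sum_{j\le h,\ j\text{ odd}}s_jt_j+a'.\tag{7}$$
Here $a,a'\in\mathbb F_2$ depend on $f$ and $P$ but not on $\zeta$. Each event in (G1) or (G2) involves at most two primes. By a union bound costing a factor of at most $16$, we may treat these constants as fixed.

Consider one $\zeta$, or a pair belonging to the same prime whose values of $\tau$ are not conjugate over $\mathbb F_2$. Let $\mathcal A$ be the product of the corresponding fields $\mathbb F_2(\tau)$. It is generated by the tuple $\tau$, which is a unit.

As in Lemma 4, the $t_j$ with $j\le h$ even span, together with $1$, the ring $\mathbb F_2[\tau^2]=\mathcal A$. Those with $j\le h$ odd span $\tau\mathbb F_2[\tau^2]=\mathcal A$. So the affine map $\mathbf s\mapsto(\alpha,\beta)\in\mathcal A\times\mathcal A$ has image of codimension at most one. By Lemma 3,
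$$\Pr((\alpha,\beta)\in\mathcal L)\ll2^{-3\rho/5}\tag{8}$$
for every $\mathbb F_2$-affine subspace $\mathcal L\subseteq\mathcal A\times\mathcal A$ of codimension $\rho$. In particular, (G1) fails with probability $O(n2^{-3T/5})$.

*Proof of (G2).* For nonzero field elements, $\alpha^{e-1}/\beta^e=\alpha'^{\,e-1}/\beta'^{\,e}$ implies
$$\alpha'=c^e\alpha,\qquad\beta'=c^{e-1}\beta,\qquad\text{where }c=\frac{\alpha'\beta}{\alpha\beta'}.\tag{9}$$

First suppose that $\iota_\zeta$ lies in a proper subfield $\mathbb F_{2^\delta}$ of $\mathbb F_2(\tau)=\mathbb F_{2^k}$. Then (9) holds with $(\alpha',\beta')=(\alpha^{2^\delta},\beta^{2^\delta})$. The element $c=(\alpha/\beta)^{2^\delta-1}$ has at most $2^{k-\delta+1}$ possible values.

For each $c$, each of the two equations is $\mathbb F_2$-linear and has at most $2^\delta$ solutions. Together they have codimension at least $2(k-\delta)$. Since $\delta\le k/2$, (8) bounds the probability by
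$$\ll2^{k-\delta}\,2^{-6(k-\delta)/5}\le2^{-k/10}.$$
Thus, outside an event of probability $O(n^22^{-T/10})$, each $\iota_\zeta$ generates $\mathbb F_2(\tau(\zeta))$.

Assume this, and suppose that $\iota_\zeta=\iota_{\zeta'}$ with $\zeta\neq\zeta'$. Then the two fields coincide, say with degree $k$.

The elements $\tau(\zeta)$ and $\tau(\zeta')$ are not conjugate. Otherwise $\zeta$ and $\zeta'$ belong to the same prime, and (7) gives $\iota_{\zeta'}=\iota_\zeta^{2^i}\ne\iota_\zeta$ for some $0<i<k$.

For each of the fewer than $2^k$ values of $c$, the equations (9) have codimension $2k$. Apply (8), after conditioning on one prime if the two primes differ. The probability is $O(2^{k-6k/5})$. Summing over pairs proves (G2).

*Proof of (G3).* Partition $\mathcal Z$ into orbits $\mathcal O$ under $\tau\mapsto\tau^2$. Each orbit is a cycle of some length $k\ge T$, which we identify with $\mathbb Z/k$. All its elements belong to one prime.

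Given $Z$, let $\rho_{\mathcal O}$ be the dimension of the $\mathbb F_2$-span of the cyclic shifts of the indicator of $Z\cap\mathcal O$. Put $\rho(Z)=\max_{\mathcal O}\rho_{\mathcal O}$. We first show that
$$\Pr\Bigl(\sum_{\zeta\in Z}\gamma_\zeta\in\mathbb F_4\Bigr)\ll2^{-3\rho(Z)/5}.\tag{10}$$

Choose $\mathcal O$ attaining the maximum, let $P$ be its prime, and condition on the other primes. Let $Z_P$ be the part of $Z$ belonging to $P$. By (3), for $\zeta\in Z_P$,
$$\gamma_\zeta=\sum_{i=1}^{(m-1)/2}s_{ei}\,t_i(\zeta)^e+\text{constant}.$$
Apply Lemma 4 to the tuple of all $\zeta\in Z_P$, with $m$ in place of $d$. Modulo $\mathbb F_2$, the image of the linear part of $\mathbf s\mapsto\sum_{Z_P}\gamma_\zeta$ contains
$$\Bigl(\sum_{\zeta\in Z_P}G(\tau(\zeta))\Bigr)^e\qquad\text{for every }G\in\mathbb F_2[X].$$

By the Chinese remainder theorem, $G$ can vanish on the other orbits and take any value $\xi\in\mathbb F_{2^k}$ at the base point of $\mathcal O$. The inner sum is then $\sum_{i\in Z\cap\mathcal O}\xi^{2^i}$. By the normal basis theorem, this linear function of $\xi$ has rank $\rho_{\mathcal O}$. Raising to the power $e$ preserves the rank, and reducing modulo $\mathbb F_4$ lowers it by at most two. Lemma 3 gives (10).

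Next we count the sets $Z$ with $|Z|\le\sqrt n$ and $\rho(Z)=\rho$. On each orbit, the indicator of $Z$ is a periodic linear recurrence sequence of order at most $\rho$. Such a sequence vanishes if $\rho$ consecutive terms vanish. Two such sequences coincide if they agree on $2\rho$ consecutive terms.

By the first fact, $\rho|Z\cap\mathcal O|\ge T$ for every orbit that $Z$ meets. Hence $\rho\ge(\log n)^2$, and $Z$ meets at most $\rho/(\log n)^2$ orbits.

By averaging, each such orbit has a window of length $2\rho$ containing at most $2\rho|Z\cap\mathcal O|/T$ points of $Z$. By the second fact, $Z$ is determined by the starting points of these windows and the points of $Z$ inside them. These two sets have sizes at most $\rho/(\log n)^2$ and $2\rho/(\log n)^2$.

Since $|\mathcal Z|<n$, there are at most $\exp(3\rho/\log n)$ such sets $Z$. By (10), (G3) fails with probability
$$\ll\sum_{\rho\ge(\log n)^2}\exp(3\rho/\log n)\,2^{-3\rho/5}=o(1).\qquad∎$$

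### 6.3. The local structure of a cluster

Let $\zeta\in\mathcal Z$, and put $\Sigma=-R/V$ in the notation of Lemma 1. The denominator is a unit on the residue disc of $\zeta$, and
$$z^d=1+2\Sigma(z)\quad(z\in C_\zeta),\qquad\bar\Sigma=S+bu^d.\tag{11}$$

**Lemma 6.** We have $(\prod_{z\in C_\zeta}z)^m=1+2\xi$ with $\xi\in W$ and $\bar\xi\in\gamma_\zeta+\mathbb F_2$.

*Proof.* The ring $\mathcal B=W[u]/\prod_{z\in C_\zeta}(u-z)$ is local and free of rank $e$. Its reduction is $\mathcal B/2\mathcal B=\overline{\mathbb F}_2[u]/(u^e-\zeta^e)$.

Put $w=u^m$. In the reduction, $u^j$ is a nonzero scalar multiple of $w^i$, where $0\le i<e$ and $im\equiv j\pmod e$. If $e\mid j$, then $u^j=\zeta^j$.

So $1,w,\dots,w^{e-1}$ is a basis of $\mathcal B$. By Lemma 1,
$$w^e=1+2\Sigma=1+2\sum_{i<e}\xi_iw^i,\qquad \xi_i\in W,\quad\bar\xi_0=\gamma_\zeta+b.$$
The norm of $w$ is therefore $\pm(1+2\xi_0)$. ∎

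**Lemma 7.** Assume (G1), and let $\zeta,\zeta'\in\mathcal Z^+$.

1. The image of $I$ in the permutation group of $C_\zeta$ is doubly transitive, with cyclic point stabilizers.
2. No ratio of distinct elements of $C_\zeta$ is a root of unity.
3. If the representations $\mathbb Q^{C_\zeta}$ and $\mathbb Q^{C_{\zeta'}}$ of $I$ are isomorphic, then $\zeta$ and $\zeta'$ have the same $e$, and $\iota_\zeta=\iota_{\zeta'}$.

*Proof.* Fix $z\in C_\zeta$ and put $X=z/\tilde\zeta-1$. By Lemma 2, $I$ is transitive, $[K(z):K]=e$, and $X$ is a uniformizer of $K(z)$. The coefficient $\binom di$ is even for $0<i<e$ and odd for $i=e$. So (11) gives
$$\overline{X^e/2}=\alpha_\zeta.\tag{12}$$

Let $z_1=z(1+Y)$ be another element of $C_\zeta$, so that $v(Y)>0$. Subtract the two instances of (11) and expand in $Y$. This gives $\sum_{i\ge1}a_iY^{i-1}=0$ with integral coefficients, where
$$\overline{a_1/2}=\beta_\zeta\neq0,\qquad v(a_i)\ge1\quad(i<e),\qquad\bar a_e=1.$$
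Only the terms $i=1$ and $i=e$ can have minimal valuation. They must cancel to leading order, so
$$v(Y)=\frac1{e-1},\qquad\overline{Y^{e-1}/2}=\beta_\zeta.\tag{13}$$

(1) The value group of $K(z)$ is $\frac1e\mathbb Z$. By (13), $K(z,z_1)/K(z)$ has degree at least $e-1$, hence exactly $e-1$. This proves double transitivity. The degree is odd and the residue field is algebraically closed, so the extension is tame and cyclic. In particular it contains all of $C_\zeta$, and its Galois group is the point stabilizer.

(2) By (G1), $S'(\zeta)\ne0$. So $z_1^d-z^d=2(\Sigma(z_1)-\Sigma(z))$ has valuation exactly $1+v(Y)$, which is finite and greater than $1$. But every root of unity $\eta\ne1$ has $v(\eta-1)\le1$.

(3) The two representations have the same dimension, kernel and character. A generator of the stabilizer of $z$ in the common image therefore fixes some $z'\in C_{\zeta'}$. Thus $K(z')\subseteq K(z)$, and the degrees force equality.

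Both $X$ and $X'=z'/\tilde\zeta'-1$ are uniformizers of this field. So $X'=\sum_{i<e}c_iX^i$ with $c_i\in W$, $c_0\in2W$ and $c_1$ a unit. Choose $\sigma\in I$ that moves $z$. Both $X'/X$ and $(\sigma X'-X')/(\sigma X-X)$ reduce to $\bar c_1$.

Taking $z_1=\sigma z$, we have $\sigma X-X=(1+X)Y$, and likewise for $X'$. Now (12) and (13) give $\alpha_{\zeta'}=\bar c_1^{\,e}\alpha_\zeta$ and $\beta_{\zeta'}=\bar c_1^{\,e-1}\beta_\zeta$. Hence $\iota_{\zeta'}=\iota_\zeta$. ∎

### 6.4. Completion of the proof

Assume (G1)–(G3). Consider the $I$-equivariant linear map
$$\Phi:\bigoplus_{\zeta\in\mathcal Z}\mathbb Q^{C_\zeta}\longrightarrow\overline{\mathbb Q}_2^{\times}\otimes_{\mathbb Z}\mathbb Q$$
that sends the basis vector of $z$ to the class of $qz^2$. Since $qz^2=\exp(\pm2i\theta_j)$, its kernel is, up to signs of coordinates, the space of rational relations among the $\theta_j$ $(j\in J)$ modulo $\mathbb Q\pi$.

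For $\zeta\in\mathcal Z^+$, let $U_\zeta\subset\mathbb Q^{C_\zeta}$ be the subspace of vectors with coordinate sum zero. By Lemma 7(1), it is a nontrivial irreducible representation. By Lemma 7(3) and (G2), the $U_\zeta$ are pairwise non-isomorphic. By Lemma 7(2), none lies in $\ker\Phi$.

The source of $\Phi$ is the direct sum of the $U_\zeta$ and a representation on which $I$ acts trivially. Decomposing $\ker\Phi$ into isotypic components, we conclude that
$$\text{every vector in }\ker\Phi\text{ is constant on each cluster.}\tag{14}$$

*Proof of part 1.* Choose the sign with $\pm q\equiv1\pmod4$. A square root of $\pm q$ is $r=1+2\xi$, where $\xi^2+\xi=(\pm q-1)/4$. Thus $\xi\in W$ and $\bar\xi\in\mathbb F_4$. Put
$$w_\zeta=r^d\Bigl(\prod_{z\in C_\zeta}z\Bigr)^m\in1+2W.$$
Its class is $\frac m2\Phi(\mathbf 1_{C_\zeta})$. By Lemma 6, the homomorphism $\phi:1+2W\to\overline{\mathbb F}_2$ given by $1+2y\mapsto\bar y$ sends $w_\zeta$ into $\gamma_\zeta+\mathbb F_4$.

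Suppose that a nonzero vector of $\ker\Phi$ has at most $\sqrt n$ nonzero coordinates. By (14), after rescaling, some product $\prod w_\zeta^{a_\zeta}$ is a root of unity. Here the $a_\zeta$ are integers with greatest common divisor $1$, and at most $\sqrt n$ of them are nonzero.

The only roots of unity in $1+2W$ are $\pm1$. Applying $\phi$ gives $\sum_{a_\zeta\text{ odd}}\gamma_\zeta\in\mathbb F_4$, which contradicts (G3).

*Proof of part 2.* By (14), for almost all $f$ the angle rank is at least
$$|J|-|\mathcal Z|\ge g-o(g)-\frac12\sum_{P\mid f}m(\deg P).$$
Moreover,
$$\mathbb E\sum_{P\mid f}m(\deg P)\le\sum_{d\le n}\frac{q^d}d\,\frac{|\mathcal H_{n-d}|}{|\mathcal H_n|}\,m(d)=\sum_{d\le n}\frac1{e(d)}+O(1)=\frac{2n}3+O(1).$$
So the average angle rank is at least $g-n/3-o(g)=g/3-o(g)$. ∎

## 7. Proof of Corollary D

Take $f$ and $J$ as in Section 6.

(1) Call two of the $2g$ Frobenius eigenvalues, listed with multiplicity, *equivalent* if their ratio is a root of unity. By Theorem C, the $2|J|$ eigenvalues coming from $J$ are pairwise inequivalent. At most $2(g-|J|)$ of them are equivalent to one of the others. So $2g-o(g)$ of them are equivalent to no other eigenvalue. This property passes to Galois conjugates.

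Their minimal polynomials occur once in the characteristic polynomial of Frobenius. They therefore correspond to simple factors $A_i$ of total dimension $g-o(g)$.

Every power of Frobenius has irreducible characteristic polynomial on each $A_i$, and these polynomials are distinct for distinct $i$. Hence the $A_i$ are absolutely simple and pairwise geometrically non-isogenous. Each $A_i$ has an eigenvalue reducing to a good $\zeta$, so
$$2\dim A_i\ge[\mathbb F_2(\zeta):\mathbb F_2]\ge T\ge2\sqrt n.$$

(2) By Theorem A we may also assume that $M(\chi_f)\le(\log n)^5$. The explicit formula [BDKL, §2.1] gives, as $N\to\infty$,
$$\Pi_f(N)=-\frac{1+(-1)^N}2-2\sum_{j=1}^g\cos(N\theta_j)+o(1).$$

By Theorem C, the moments in $N$ of $2\sum_{j\in J}\cos(N\theta_j)$ of order at most $\sqrt n$ equal those of $2\sum_{j\in J}\cos\Theta_j$, where the $\Theta_j$ are independent and uniform on the circle. After division of the sum by $\sqrt{2g}$, each fixed moment tends to the corresponding Gaussian moment.

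The mean square of the sum over $j\notin J$ is the sum of the squared multiplicities of its frequencies. This is at most $2(g-|J|)+M(\chi_f)^2=o(g)$. The method of moments and Chebyshev's inequality finish the proof. ∎

## References

[AB] Y. Aubry and R. Blache, *On some questions related to the Gauss conjecture for function fields*, J. Number Theory 128 (2008), 2053–2062.

[BDKL] A. Bailleul, L. Devin, D. Keliher and W. Li, *Exceptional biases in counting primes over function fields*, arXiv:2302.13665.

[BF] H. M. Bui and A. Florea, *Zeros of quadratic Dirichlet L-functions in the hyperelliptic ensemble*, Trans. Amer. Math. Soc. 370 (2018); arXiv:1605.07092.

[CDF+] E. Costa, R. Donepudi, R. Fernando, V. Karemaker, C. Springer and M. West, *Restrictions on Weil polynomials of Jacobians of hyperelliptic curves*, arXiv:2002.02067.

[Cha] B. Cha, *Chebyshev's bias in function fields*, Compos. Math. 144 (2008).

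[ELS] J. S. Ellenberg, W. Li and M. Shusterman, *Nonvanishing of hyperelliptic zeta functions over finite fields*, Algebra Number Theory 14 (2020); arXiv:1901.08202.

[FIMR] J. B. Friedlander, H. Iwaniec, B. Mazur and K. Rubin, *The spin of prime ideals*, Invent. Math. 193 (2013).

[KM] P. Koymans and D. Milovic, *Joint distribution of spins*, arXiv:1809.09597.

[Ko] E. Kowalski, *The large sieve, monodromy, and zeta functions of algebraic curves, II: independence of the zeros*, Int. Math. Res. Not. (2008).

[KP] P. Kurlberg and C. Pomerance, *On the period of the linear congruential and power generators*, Acta Arith. 119 (2005); arXiv:math/0405120.

[KPS] P. Koymans, C. Pagano and M. Shusterman, *Chowla's non-vanishing conjecture over* $\mathbb F_q(T)$, arXiv:2609.11855.

[LN] R. Lidl and H. Niederreiter, *Finite Fields*, 2nd ed., Cambridge University Press, 1997.
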